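# On $p$-adic Analytic Class Field Towers of Function Fields

Claude

*Autonomous unpublished manuscript*

According to a conjecture of Fontaine and Mazur [8], the Galois group of the $p$-class field tower of a number field has no infinite $p$-adic analytic quotient. In its weakest form the conjecture says that this group is not itself infinite and analytic. Equivalently, the $p$-ranks of the class groups should be unbounded in every infinite tower. This is a question of Stark, see [10].

Class field theory gives results mainly for powerful groups. Boston [3] excludes infinite powerful tower groups for cyclic extensions, of degree prime to $p$, of a field with class number prime to $p$. Wingberg [19] does the same for most CM-fields containing $\mu_p$. He observes that an extension of Boston's theorem to all analytic groups would answer the question for a large class of CM-fields. Using modularity theorems, Luo recently obtained the following, [16] theorems 1.7 and 1.9:

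> Let $p\geq 5$ and let $k$ be an imaginary quadratic number field. If its $p$-class tower group embeds into $GL_2(\mathbb Z_p)$, or has Zassenhaus type $(3,3)$, then it is finite.

For a global function field one requires the primes at infinity to split completely in the tower. Boston's argument remains valid, see also [1]. Ihara [11] and Frey, Kani and Völklein [9] obtained infinite analytic *quotients* of tower groups from special families of abelian varieties. To our knowledge, no global field was known whose *whole* tower group is infinite and analytic. We will show that such fields exist, and even have positive density in the simplest family of CM-type.

> Let $p\geq 5$ and let $q$ be a sufficiently large odd prime power with $q\not\equiv 0,\pm1 \bmod p$. For all large odd $n$, at least the proportion $1/(10p^2)$ of the monic squarefree $f\in\mathbb F_q[t]$ of degree $n$ have the following property: the $p$-class tower group of the imaginary quadratic field $\mathbb F_{q^2}(t,\sqrt f)$ is isomorphic to a Sylow pro-$p$-subgroup of $SL_2(\mathbb Z_p)$.

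These towers are infinite, and all class groups in them have $p$-rank at most 3. So for function fields Stark's question has a negative answer, and the extension of Boston's theorem asked for in [19] is false. Our second result shows that there is no restriction on the dimension or the Dynkin type.

> Let $\mathbf G$ be a simply connected simple Chevalley group and let $p$ be sufficiently large. Then every open pro-$p$-subgroup of $\mathbf G(\mathbb Z_p)$ is the $p$-class tower group of infinitely many global function fields with a fixed constant field.

We do not decide the conjecture for any new number field. What follows for number fields is that even its weakest form cannot be proved by arguments valid for all global fields.

The proofs rest on one observation. At a prime of a function field the decomposition group can be dihedral, and a dihedral group can act on a semisimple Lie algebra without fixed vectors. Splitting at that prime is then automatic, and having a given analytic tower group can be certified on finitely many finite quotients. We count these quotients on Hurwitz spaces, following the method of [7] and [15]. The use of the Euler characteristic to lift representations of curves goes back to de Jong [5]. Analytic pro-$p$-completions of 3-manifold groups appear in [4].

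# 1 A counting theorem

Throughout the paper:

| | |
|---|---|
| $p$ | is a prime number $\geq 5$, |
| $q$ | is an odd prime power, prime to $p$, |
| $k_0$ | is the field $\mathbb F_q(t)$, |
| $k$ | is a finite separable extension of $k_0$, |
| $S$ | is the set of primes above the prime $\infty$ of $k_0$, |
| $L_k$ | is the maximal unramified $p$-extension of $k$ in which $S$ splits completely, |
| $P_k$ | is the Galois group of $L_k$ over $k$, |
| $\mathcal M_n$ | is the set of monic squarefree polynomials of degree $n$ in $\mathbb F_q[t]$, |
| $h^i$ | is the $\mathbb F_p$-dimension of $H^i$. |

Omitted coefficients are $\mathbb F_p$. Subgroups and generation are understood topologically.

**Lemma 1.1** *Let $K|k_0$ be a finite Galois extension with group $H$ and ramification indices prime to $p$. Let $M$ be the maximal unramified $p$-extension of $K$, without condition at $S$, and let $\hat\Pi=G(M|k_0)$. Let $V$ be a finite $\mathbb F_p[H]$-module such that $V(-1)$ has trivial coinvariants under the absolute Galois group of $k_0$. Then*
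$$h^2(\hat\Pi,V)\leq h^1(\hat\Pi,V)-h^0(\hat\Pi,V).$$

**Proof:** Let $C$ be the smooth projective curve of $K$ and let $\mathcal X=[C/H]$ be the quotient stack. The cover of $\mathcal X$ defined by $M$ has trivial $H^1(-,\mathbb F_p)$. Hence $H^i(\hat\Pi,V)\to H^i(\mathcal X,V)$ is bijective for $i\leq1$ and injective for $i=2$.

The stabilizers of $\mathcal X$ have order prime to $p$, so $H^i(\mathcal X,V)$ is the cohomology of the direct image of $V$ on $\mathbb P^1$. Over $\bar{\mathbb F}_q$ this cohomology is finite and vanishes above degree 2. In degree 2 it consists of the geometric coinvariants of $V(-1)$. Thus over $\mathbb F_q$ the Euler characteristic is zero, and $H^i(\mathcal X,V)=0$ for $i\geq3$ by assumption. $\square$

Let $\Omega$ be the union of the fields $\bar{\mathbb F}_q((t^{-1/m}))$, $m$ prime to $q$. Let $\Phi$ be the $q$-Frobenius acting on the coefficients, and let $\gamma$ be a generator of $G(\Omega|\bar{\mathbb F}_q((1/t)))$. Then $\Phi\gamma\Phi^{-1}=\gamma^q$.

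For $f\in\mathcal M_n$ consider, inside $\Omega$, the maximal tame extension of $\bar{\mathbb F}_q(t)$ which is unramified outside $f\infty$. Let $\pi_f$ be its Galois group. Its Galois group over $k_0$ is $\pi_f\rtimes\langle\Phi\rangle$, and $\langle\gamma,\Phi\rangle$ is a decomposition group at $\infty$.

We call a triple $(\Gamma,\tau,\varphi)$ *admissible* if

(a) $\Gamma$ is a finite group and $H_2(\Gamma,\mathbb Z)$ is a $p$-group,

(b) $\tau\in\Gamma$ has order $e$ prime to $p$, and its conjugacy class $c$ generates $\Gamma$ and contains all generators of $\langle\tau\rangle$,

(c) $\varphi$ is an automorphism of $\Gamma$ of order 2 with $\varphi(\tau)=\tau^{-1}$.

Let $N_f(\Gamma)$ be the set of homomorphisms $\alpha:\pi_f\rtimes\langle\Phi\rangle\to\Gamma\rtimes\langle\varphi\rangle$ which send the generators of the inertia groups at the zeros of $f$ into $c$ and satisfy
$$\alpha(\pi_f)=\Gamma,\qquad\alpha(\gamma)=\tau,\qquad\alpha(\Phi)=\varphi .$$

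**Theorem 1.2** *Let $(\Gamma,\tau,\varphi)$ be admissible. There are constants $n_0,q_0,C$ with the following property. If $n\geq n_0$ is odd, and $q\geq q_0$ is prime to $|\Gamma|$ with $q\equiv-1\bmod e$ and $q^2\not\equiv1\bmod p$, then*
$$\Big|\frac1{|\mathcal M_n|}\sum_{f\in\mathcal M_n}|N_f(\Gamma)|-1\Big|\leq Cq^{-1/2}.$$

**Proof:** Let $X_n$ be the Hurwitz scheme of connected $\Gamma$-covers of $\mathbb A^1$ with $n$ branch points of type $c$, pointed over the tangential base point at $\infty$, see [12] §2. It is finite étale over the configuration space $\mathrm{Conf}_n$ over $\mathbb Z[1/|\Gamma|]$. Its geometric points above $f\in\mathcal M_n$ are the surjections $\alpha:\pi_f\to\Gamma$ of inertia type $c$. We twist $X_n$ over $\mathbb F_q$ by the involution $\varphi$, so that Frobenius acts by $\alpha\mapsto\varphi\circ\alpha\circ\Phi^{-1}$. The sum in the theorem is then the number of rational points with $\alpha(\gamma)=\tau$.

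Let $\tilde\Gamma\to\Gamma$ be a Schur cover, with kernel $Z=H_2(\Gamma,\mathbb Z)$. By (b) we have $|\Gamma^{ab}|\leq2$. Hence the cover is unique, and $\varphi$ lifts uniquely to an involution of it. Every element of $c$ has a unique lift of order $e$, and these lifts form a conjugacy class $\tilde c$. Therefore every $\alpha$ has a unique lift $\tilde\alpha$ of inertia type $\tilde c$. If $\alpha(\gamma)=\tau$, then
$$\tilde\alpha(\gamma)=z\tilde\tau\quad\text{with } z\in Z,$$
where $\tilde\tau\in\tilde c$ lifts $\tau$. Over $W(\bar{\mathbb F}_q)$ the value $z$ defines an open and closed subscheme $X_n(z)$.

We use the theorem of Conway and Parker, in the form of [20] theorems 2.5 and 3.1. For large $n$, the braid group is transitive on the generating tuples in $\tilde c^{\,n}$ with a given product, and every product which is possible in $\Gamma^{ab}$ occurs. As $n$ is odd, it follows that every $X_n(z)(\mathbb C)$ is non-empty and connected.

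By [13] theorem 1.4.1 there are constants $I,J$ such that $H_i(X_n(\mathbb C),\mathbb Z)$ is independent of $n$ for $n>Ii+J$. Moreover, $X_n(\mathbb C)$ is homotopy equivalent to a complex with at most $(2|\Gamma|)^n$ cells, [7] proposition 2.5. So its $i$-th Betti number is at most $B^{i+1}$, with $B$ independent of $n$ and $i$. By [7] proposition 7.7, applied to the ordered configuration space as in the proof of [7] proposition 7.8, the scheme $X_n(z)_{\bar{\mathbb F}_q}$ is connected too. Its $\ell$-adic Betti numbers satisfy the same bound for large $\ell$.

Frobenius maps $X_n(z)$ to $X_n(\varphi(z)^{1/q})$. If $\varphi(z)=z^q$, then $z^{q^2-1}=1$, and so $z=1$. Thus exactly one of these components is defined over $\mathbb F_q$. It is smooth of dimension $n$. By the trace formula and Deligne's bounds, its number of points differs from $q^n$ by at most $q^n\sum_{i\geq1}B^{i+1}q^{-i/2}$. Since $|\mathcal M_n|=q^n-q^{n-1}$, the theorem follows. $\square$

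**Remark:** For the groups of order $2p^m$ used in theorem 4.2, the bound on the Betti numbers already follows from [7] theorem 6.1.

# 2 Pro-$p$-groups with two commuting involutions

Let $\Delta=\langle\sigma,\varphi\rangle\cong(\mathbb Z/2\mathbb Z)^2$. Let $\chi_1,\chi_2,\chi_3$ be its characters with kernels $\langle\varphi\rangle,\langle\sigma\varphi\rangle,\langle\sigma\rangle$. An element $g$ of a pro-$p$-group with $\Delta$-action has *type* $\chi$ if $\delta(g)=g^{\chi(\delta)}$ for all $\delta\in\Delta$.

Under an equivariant surjection, an element $g$ of type $\chi_i$ has a preimage of type $\chi_i$. Indeed, since $p$ is odd, $g^{1/2}$ has a preimage $w$ fixed by $\ker\chi_i$, and one takes $w\,\delta(w)^{-1}$ with $\delta\notin\ker\chi_i$.

Let $F$ be the free pro-$p$-group on generators $x,y$ of types $\chi_1,\chi_2$. We denote the descending central series by $C_n$ and the Zassenhaus filtration by a lower index $(n)$. Thus $F_{(3)}=F^pC_3(F)$ and $F_{(4)}=F^pC_4(F)$. Put
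$$N=F^{p^2}C_2(F)^pC_4(F),\qquad \bar F=F/N .$$
Since $p\geq5$, the group $F_{(3)}/N$ is central in $\bar F$ and elementary abelian. It has the basis
$$x^p,\ [x,y,y]\quad(\text{type }\chi_1),\qquad y^p,\ [y,x,x]\quad(\text{type }\chi_2).$$

We call a finitely generated pro-$p$-group $P$ with $\Delta$-action *balanced* if $P^{ab}$ is finite, $\sigma$ acts on $H^1(P)$ by $-1$, and
$$\dim H^2(P)^\chi\leq\dim H^1(P)^\chi\quad\text{for all characters }\chi\text{ of }\Delta.$$

Let $P$ be balanced with $H^1(P)\cong\chi_1\oplus\chi_2$, and let $F\to P$ be an equivariant surjection with kernel $R$. Then $R/R^p[R,F]$ is dual to $H^2(P)$. So $R$ is normally generated by two elements $r_1,r_2$ of types $\chi_1,\chi_2$. They lie in $F_{(3)}$, because $F_{(2)}/F_{(3)}$ has type $\chi_3$. Hence
$$r_1\equiv x^{p\alpha_1}[x,y,y]^{\beta_1},\qquad r_2\equiv y^{p\alpha_2}[y,x,x]^{\beta_2}\mod N\tag{1}$$
with $\alpha_i,\beta_i\in\mathbb F_p$. The group $P$ has *Zassenhaus type* $(3,3)$ if $\beta_1\beta_2\neq0$, that is, if $P_{(3)}=P_{(4)}$.

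For the action of $\sigma$ alone, Pink [17] has shown that a strong Schur $\sigma$-group of type $(3,3)$ is either finite or open in a form of $PGL_2(\mathbb Q_p)$. The second involution rules out the finite case.

**Proposition 2.1** *Let $P$ be balanced, with $H^1(P)\cong\chi_1\oplus\chi_2$, and of Zassenhaus type $(3,3)$.*

(i) *$P$ is isomorphic to an open subgroup of the norm one group of a quaternion algebra over $\mathbb Q_p$.*

(ii) *If $\alpha_1=4\beta_1$ and $\alpha_2=-4\beta_2$, then $P$ is isomorphic to a Sylow pro-$p$-subgroup of $SL_2(\mathbb Z_p)$.*

**Proof:** Let $\Lambda=\mathbb Z_p[[u,v]]$, with maximal ideal $\mathfrak m$, and let
$$A=\Lambda\oplus\Lambda X\oplus\Lambda Y\oplus\Lambda XY,\qquad X^2=u,\quad Y^2=v,\quad YX=-XY .$$
The group $\Delta$ acts on $A$, through $\chi_1$ on $X$ and through $\chi_2$ on $Y$. We obtain an equivariant homomorphism $\theta$ from $F$ to the elements of norm 1 by setting
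$$\theta(x)=\sqrt{1+u}+X,\qquad\theta(y)=\sqrt{1+v}+Y .$$
By equivariance, $\theta(r_1)=a_1+b_1X$ and $\theta(r_2)=a_2+b_2Y$, with $b_i\in\Lambda$ and $a_i\in1+\mathfrak m$. Since the norm is 1, the equation $b_i=0$ forces $a_i=1$. Thus the two relations impose only two equations on $u$ and $v$.

Give $X,Y$ weight 1 and $p$ weight 2, and let $A_n$ be the ideal of elements of weight $\geq n$. Then $\theta(N)\subseteq1+A_4$ and $\theta([x,y])\equiv1+2XY\bmod A_3$. Modulo $A_4$ we have
$$\theta(x^p)\equiv1+pX,\quad\theta([x,y,y])\equiv1+4vX,\quad\theta(y^p)\equiv1+pY,\quad\theta([y,x,x])\equiv1+4uY .$$
So (1) gives
$$b_1\equiv\alpha_1p+4\beta_1v,\qquad b_2\equiv\alpha_2p+4\beta_2u\mod\mathfrak m^2 .$$
By Hensel's lemma $b_1$ and $b_2$ have a common zero $(u_0,v_0)\in(p\mathbb Z_p)^2$, and
$$u_0\equiv-\frac{\alpha_2p}{4\beta_2},\qquad v_0\equiv-\frac{\alpha_1p}{4\beta_1}\mod p^2.\tag{2}$$
Let $A^0$ be the specialization of $A$ at this point. We get a homomorphism $\theta_0:P\to(A^0)^\times$.

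We show that $\theta_0$ is injective. Choose $z\in F_{(2)}$ of type $\chi_3$ with $z\equiv[x,y]\bmod F_{(3)}$. The restricted Lie algebra $\bigoplus P_{(n)}/P_{(n+1)}$ is generated by the classes of $x$ and $y$, see [6] chapter 12, and all brackets of length 3 vanish. Hence it is spanned by the classes of the elements $x^{p^i},y^{p^i},z^{p^i}$. By successive approximation,
$$P=\{x^\lambda y^\mu z^\nu:\ \lambda,\mu,\nu\in\mathbb Z_p\}.$$

The elements $\theta_0(x),\theta_0(y),\theta_0(z)$ lie in $\mathbb Z_p[X],\mathbb Z_p[Y],\mathbb Z_p[XY]$, and their coefficients of $X,Y,XY$ respectively are units. Each generates a group isomorphic to $\mathbb Z_p$, because a $\mathbb Q_p$-algebra of dimension 2 has no unit of order $p$. Suppose that $\theta_0(x^\lambda y^\mu z^\nu)=1$. Write $\theta_0(x^\lambda)=a+bX$ and $\theta_0(y^\mu)=a'+b'Y$, where $a,a'\equiv1\bmod p$. Their product lies in $\mathbb Z_p[XY]$, so $a'b=ab'=0$. This gives $\lambda=\mu=0$, and then $\nu=0$.

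Since $P^{ab}$ is finite, the image of $r_1$ in $F^{ab}$ is $x^m$ with $m\neq0$. If $v_0=0$, we would get $\theta_0(x)^m=1$ in $A^0/(Y)=\mathbb Z_p[X]$, which is impossible. So $v_0\neq0$, and likewise $u_0\neq0$. Therefore $A^0\otimes\mathbb Q_p$ is a quaternion algebra. The Lie algebra of $\theta_0(P)$ contains $X$, $Y$ and $XY$, which proves (i).

In case (ii) we have $u_0\equiv p$ and $v_0\equiv-p\bmod p^2$ by (2). We embed $A^0$ into $M_2(\mathbb Z_p)$ by
$$X\mapsto\sqrt{u_0/p}\begin{pmatrix}0&1\\p&0\end{pmatrix},\qquad Y\mapsto\sqrt{-v_0/p}\begin{pmatrix}0&1\\-p&0\end{pmatrix},$$
taking square roots in $1+p\mathbb Z_p$. Then $P$ maps into the Sylow subgroup of matrices which are upper unipotent modulo $p$. The Frattini quotient of this group is given by $(g_{ij})\mapsto(g_{12},g_{21}/p)\bmod p$. There $x$ and $y$ map to $(1,1)$ and $(1,-1)$, so the map is onto. $\square$

Now we express the hypothesis of (ii) in terms of finite quotients. Let
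$$s_1=x^{4p}[x,y,y],\qquad s_2=y^{-4p}[y,x,x],\qquad Q=\bar F/\langle s_1,s_2\rangle .$$
The group $Q$ has order $p^5$. Consider its four central extensions
$$E_1=\bar F/\langle s_2\rangle,\quad E_2=\bar F/\langle s_1\rangle,\quad E_3=Q\times\mathbb F_p(\chi_1),\quad E_4=Q\times\mathbb F_p(\chi_2).$$
We call an equivariant surjection $P\to Q$ *good* if it does not lift to an equivariant surjection onto any $E_i$.

**Corollary 2.2** *Let $P$ be balanced and assume that there is a good surjection $P\to Q$. Then $P$ is isomorphic to a Sylow pro-$p$-subgroup of $SL_2(\mathbb Z_p)$, and there are at most $4p^2$ equivariant surjections $P\to Q$.*

**Proof:** Since there is no surjective lift to $E_3$ or $E_4$, we have $H^1(P)=H^1(Q)\cong\chi_1\oplus\chi_2$. Choose $F\to P$ compatible with the maps to $Q$. Then $r_i\equiv s_i^{\beta_i}\bmod N$. If $\beta_i=0$, the surjection lifts to $E_i$. So $\beta_1\beta_2\neq0$, and proposition 2.1(ii) applies.

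The fixed groups of $\varphi$ and $\sigma\varphi$ in $Q$ are $\langle x\rangle$ and $\langle y\rangle$, both of order $p^2$. Hence any equivariant surjection $P\to Q$ is given by $x\mapsto x^a$, $y\mapsto y^b$ with $a,b\in(\mathbb Z/p^2)^\times$. The induced map on $F$ kills $N$ and $r_1$, hence $s_1$. But the image of $s_1$ is $x^{4pa(1-b^2)}$. Thus $b\equiv\pm1\bmod p$, and in the same way $a\equiv\pm1\bmod p$. $\square$

# 3 Chevalley groups over $\mathbb Z_p$

Let $\mathbf G$ be a simply connected simple Chevalley group with Coxeter number $h$, and put $e=h+1$. The number $e$ is prime to the order of the centre. In this section $p$ is large in terms of $\mathbf G$. We write
$$\mathcal G=\mathbf G(\mathbb Z_p),\qquad G=\mathbf G(\mathbb F_p),\qquad\mathfrak g=\mathrm{Lie}(\mathbf G)\otimes\mathbb F_p .$$
Let $\mathcal G_m$ be the $m$-th congruence subgroup. Then $\mathcal G_m/\mathcal G_{m+1}\cong\mathfrak g$ for $m\geq1$, and $\mathcal G_2$ is the Frattini subgroup of $\mathcal G_1$. The module $\mathfrak g$ is simple.

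By Steinberg's theorems, $G$ is quasi-simple with $H_2(G,\mathbb Z)=0$, and its simple $\mathbb F_p$-modules are the simple algebraic modules $V_\lambda$ with restricted highest weight $\lambda$. Let $|\lambda|$ be the sum of the coordinates of $\lambda$ with respect to the fundamental weights.

**Lemma 3.1** *There are a maximal torus $T$ of $\mathbf G$ over $\mathbb Z_p$, an element $\tau\in T(\mathbb Z_p)$ of order $e$ and an involution $\varphi$ of $\mathbf G$ over $\mathbb Z_p$ such that:*

(i) *$\varphi$ acts on $T$ by inversion,*

(ii) *all generators of $\langle\tau\rangle$ have conjugate images in $G$,*

(iii) *the dihedral group $D=\langle\tau\rangle\rtimes\langle\varphi\rangle$ satisfies $\mathfrak g^D=0$.*

**Proof:** The adjoint group over $\bar{\mathbb F}_p$ has exactly one class of regular elements of order $h+1$. Indeed, the Kac coordinates of such an element are all 1, except for a 2 at a special node, and the special nodes are permuted transitively by the fundamental group. This class lifts uniquely to a class of elements of order $e$ in $\mathbf G$. By uniqueness it is stable under Frobenius and under powers prime to $e$.

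The centralizers of its elements are maximal tori. By Lang's theorem its $\mathbb F_p$-points therefore form a single non-empty conjugacy class of $G$. Lift one of them, together with its centralizer, to $\tau\in T(\mathbb Z_p)$ of order $e$.

The automorphisms of $\mathbf G$ which invert $T$ form a torsor under the adjoint torus, and all of them are involutions. By the theorems of Lang and Hensel one of them is defined over $\mathbb Z_p$. It acts by $-1$ on $\mathfrak g^\tau=\mathrm{Lie}(T)\otimes\mathbb F_p$. $\square$

**Proposition 3.2**

(i) *There is a constant $C$, independent of $p$ and $\lambda$, such that $h^2(\mathcal G,V_\lambda)\leq C$.*

(ii) *If $\lambda$ is fixed and $p$ is large enough, then $H^1(\mathcal G,V_\lambda)=H^2(\mathcal G,V_\lambda)=0$.*

**Proof:** The group $\mathcal G_1$ is uniform, so its cohomology ring is $\bigwedge\mathfrak g^*$, see [14] chap. V (2.2.6) and (2.2.7). For $V=V_\lambda$ we obtain the spectral sequence
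$$E_2^{ij}=H^i(G,\textstyle\bigwedge^j\mathfrak g^*\otimes V)\Longrightarrow H^{i+j}(\mathcal G,V).$$
By [2], the dimension of $\mathrm{Ext}^i_G$ between two simple modules of restricted highest weight is bounded in terms of $i$ and the root system. This gives (i).

For (ii), let $W$ be the reduction modulo $p$ of a fixed representation of $\mathbf G$ over $\mathbb Z$. Let $\kappa\in H^2(G,\mathfrak g)$ be the class of $\mathcal G/\mathcal G_2$. We claim that for large $p$
$$H^1(G,W)=0,\qquad\mathrm{Hom}_G(\mathfrak g,W)\xrightarrow{\ \sim\ }H^2(G,W),\quad\psi\mapsto\psi_*\kappa.\tag{3}$$

Let $B=T_0U$ be the standard Borel subgroup and $\mathfrak u=\mathrm{Lie}(U)$. Restriction embeds $H^i(G,W)$ into the $T_0(\mathbb F_p)$-invariants of $H^i(U(\mathbb F_p),W)$. Every extension of $U(\mathbb F_p)$ by $W$ has nilpotency class less than $p$. Hence Lazard's correspondence gives equivariant bijections of $H^1(U(\mathbb F_p),W)$ with $H^1(\mathfrak u,W)$, and of $H^2(U(\mathbb F_p),W)$ with the group $\mathcal E$ of Lie ring extensions of $\mathfrak u$ by $W$. Multiplication by $p$ in such an extension yields an exact sequence
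$$0\longrightarrow H^2(\mathfrak u,W)\longrightarrow\mathcal E\longrightarrow\mathrm{Hom}_{\mathfrak u}(\mathfrak u,W).$$

For large $p$, the $T_0(\mathbb F_p)$-invariants of $H^i(\mathfrak u,W)$ and $\mathrm{Hom}_{\mathfrak u}(\mathfrak u,W)$ are the parts of weight zero, and they have the same dimensions as in characteristic 0. There Kostant's theorem shows that $H^i(\mathfrak u,W)$ has no weight zero for $i>0$. Furthermore $\mathrm{Hom}_B(\mathfrak u,W)\cong\mathrm{Hom}_{\mathbf G}(\mathfrak g,W)$, because $\mathfrak u^*$ induces the tangent bundle of $\mathbf G/B$, whose space of sections is the Lie algebra of $\mathbf G$. Thus $H^1(G,W)=0$ and $h^2(G,W)\leq\dim\mathrm{Hom}_G(\mathfrak g,W)$.

Let $\psi\neq0$. A root element $g=x_\alpha(1)$ satisfies $(g-1)^{p-1}W=0$. So in the extension $\psi_*\kappa$ all lifts of $g$ have the same $p$-th power. This power is the image under $\psi$ of a root vector, and it is not trivial. Hence $\psi_*\kappa\neq0$, and (3) is proved.

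We apply (3) to $V$ and to $\mathfrak g^*\otimes V$. It gives $E_2^{10}=E_2^{11}=0$, and shows that $d_2:E_2^{01}\to E_2^{20}$ is bijective. Let $\iota\in H^1(\mathcal G_1,\mathfrak g)^G$ be the canonical class, so that $d_2\iota=\pm\kappa$. Every element of $E_2^{02}$ has the form $\psi_*(\iota\cup\iota)$ with an alternating $G$-homomorphism $\psi:\mathfrak g\otimes\mathfrak g\to V$, and
$$d_2\,\psi_*(\iota\cup\iota)=\pm2\,\psi_*(\kappa\cup\iota).$$
Under (3) the right side corresponds to $\pm2\psi\in\mathrm{Hom}_G(\mathfrak g,\mathfrak g^*\otimes V)$. So $d_2$ is injective on $E_2^{02}$, and (ii) follows. $\square$

Let $\mathcal G^+=\mathcal G\rtimes\langle\varphi\rangle$. Let $\mathcal V$ be the finite set of simple $\mathbb F_p[\mathcal G^+]$-modules on which $\mathcal G$ acts non-trivially.

**Proposition 3.3** *For $p$ large enough,*
$$\sum_{V\in\mathcal V}\frac1{|V^D|}\Big(\frac1{p-1}+|H^2(\mathcal G^+,V)|-1\Big)<\frac12 .$$

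**Proof:** The restriction of $V\in\mathcal V$ to $G$ is a sum of at most two modules, each isomorphic to some $V_\lambda$ or its dual. Each $\lambda$ occurs for at most two $V$. A $G$-isomorphism between restricted simple modules is an isomorphism of algebraic modules. Therefore $\varphi$ interchanges the $T$-weight spaces of $V\otimes\bar{\mathbb F}_p$ of weights $\mu$ and $-\mu$. If $w$ is a vector whose weight is non-zero and divisible by $e$, then $w+\varphi w$ is a non-zero $D$-invariant vector.

By Premet's theorem [18], every dominant $\mu\leq\lambda$ is a weight of $V_\lambda$, since $\lambda$ is restricted and $p>3$. In each class of the weight lattice modulo the root lattice fix a dominant weight $\mu_0$ divisible by $e$. Let $2\rho$ be the sum of the positive roots. The inverse Cartan matrix has positive entries. So for $\mu_0$ in the class of $\lambda$ we have $\mu_0+2ej\rho\leq\lambda$ whenever $1\leq j\leq\varepsilon|\lambda|-C'$, where $\varepsilon>0$ and $C'$ depend only on $\mathbf G$. Hence
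$$\dim V^D\geq\varepsilon|\lambda|-C'-1 .$$

By proposition 3.2(i) there is therefore a bound $b$, independent of $p$, such that the term of $V$ is at most $p^{-\varepsilon|\lambda|/2}$ for $|\lambda|>b$. The sum of these terms tends to 0 as $p\to\infty$. The remaining terms are bounded in number, and by proposition 3.2(ii) each is at most $1/(p-1)$. $\square$

# 4 Analytic class field towers

Let $f\in\mathcal M_n$ with $n$ odd, and let $k_f=\mathbb F_{q^2}(t,\sqrt f)\subseteq\Omega$. We identify $G(k_f|k_0)$ with $\Delta$ by $\gamma\mapsto\sigma$ and $\Phi\mapsto\varphi$. The decomposition group at $\infty$ in $G(L_{k_f}|k_0)$ maps isomorphically onto $\Delta$. So
$$G(L_{k_f}|k_0)=P_f\rtimes\Delta,\qquad P_f=P_{k_f}.$$
The characters $\chi_1$ and $\chi_2$ belong to the fields $k_0(\sqrt f)$ and $k_0(\sqrt{\eta f})$, where $\eta\in\mathbb F_q^\times$ is a non-square.

**Lemma 4.1** *If $q^2\not\equiv1\bmod p$, then $P_f$ is balanced.*

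**Proof:** The $S$-class group of $k_f$ is finite and that of $\mathbb F_{q^2}(t)$ is trivial. So $P_f^{ab}$ is finite and $\sigma$ acts on it by $-1$.

Let $\hat P$ be the Galois group of the maximal unramified $p$-extension of $k_f$. Then $P_f$ is the quotient of $\hat P$ by the normal closure of one Frobenius element at the unique prime of $k_f$ above $\infty$. This element generates the Galois group of the constant $\mathbb Z_p$-extension. The five term exact sequence therefore gives
$$H^1(\hat P)\cong H^1(P_f)\oplus\mathbb F_p,\qquad H^2(P_f)\hookrightarrow H^2(\hat P),$$
where $\Delta$ acts trivially on $\mathbb F_p$. The cyclotomic character modulo $p$ has order greater than 2. So lemma 1.1 applies to every character of $\Delta$, and it gives the required inequalities. $\square$

**Theorem 4.2** *Let $p\geq5$ and let $q$ be odd with $q\not\equiv0,\pm1\bmod p$.*

(i) *Assume that $p$ divides the class numbers of $k_0(\sqrt f)$ and $k_0(\sqrt{\eta f})$, and that $P_f$ has two generators and Zassenhaus type $(3,3)$. Then $P_f$ is infinite and $p$-adic analytic of dimension 3.*

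(ii) *There are constants $n_0(p)$ and $q_0(p)$ such that for $q\geq q_0(p)$ and all odd $n\geq n_0(p)$*
$$\#\{f\in\mathcal M_n:\ P_f\text{ is isomorphic to a Sylow pro-}p\text{-subgroup of }SL_2(\mathbb Z_p)\}\ \geq\ \frac{|\mathcal M_n|}{10p^2}.$$

**Proof:** In (i) we have $H^1(P_f)\cong\chi_1\oplus\chi_2$, so the assertion follows from lemma 4.1 and proposition 2.1(i).

For (ii), let $E$ be one of the groups $Q,E_1,\dots,E_4$. It is generated by elements which are inverted by $\sigma$. So the involutions of $\Gamma=E\rtimes\langle\sigma\rangle$ form one conjugacy class which generates $\Gamma$. The Sylow 2-subgroups of $\Gamma$ are cyclic, hence $H_2(\Gamma,\mathbb Z)$ is a $p$-group. Thus $(\Gamma,\sigma,\varphi)$ is admissible.

An element of $N_f(\Gamma)$ defines an $E\rtimes\Delta$-extension of $k_0$ containing $k_f$. Its inertia groups above $f\infty$ have order 2 and its decomposition group at $\infty$ is $\Delta$, so it lies in $L_{k_f}$. Conversely, an equivariant surjection $P_f\to E$ defines an element of $N_f(\Gamma)$, because the image of $\pi_f$ is normal in $\Gamma$ and contains $\sigma$. By theorem 1.2, the average number of equivariant surjections $P_f\to E$ is therefore $1+O(q^{-1/2})$, uniformly in $n\geq n_0$.

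A surjection onto $Q$ which lifts to $E_i$, $i\leq2$, has at least $p$ lifts, obtained by multiplying one lift with the elements of $H^1(Q)^{\chi_i}$. All of them are surjective. If it lifts to a surjection onto $E_{2+i}$, then $\dim H^1(P_f)^{\chi_i}\geq2$, and there are at least $p^2-p$ such lifts. So the average number of good surjections is at least
$$1-\frac2p-\frac2{p^2-p}-O(q^{-1/2})=1-\frac2{p-1}-O(q^{-1/2}).$$
For large $q$ this is at least $2/5$. By corollary 2.2, every $f$ which contributes has the required tower group and contributes at most $4p^2$. $\square$

For $p\geq5$ the Sylow pro-$p$-subgroup of $SL_2(\mathbb Z_p)$ is $p$-valued of rank 3 in the sense of [14]. So each of its open subgroups is generated by 3 elements. This gives the bound on the $p$-ranks stated in the introduction.

**Theorem 4.3** *Let $\mathbf G$ be a simply connected simple Chevalley group with Coxeter number $h$, and let $p\geq p_0(\mathbf G)$. Let $q\geq q_0(\mathbf G,p)$ be prime to $|\mathbf G(\mathbb F_p)|$, with*
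$$q\equiv-1\bmod h+1,\qquad q^2\not\equiv1\bmod p .$$
*Then for every open pro-$p$-subgroup $P$ of $\mathbf G(\mathbb Z_p)$ there are infinitely many finite extensions $k|k_0$ with constant field $\mathbb F_{q^2}$ such that $P_k\cong P$.*

By Dirichlet's theorem, infinitely many $q$ satisfy these conditions.

**Proof:** We use the notation of section 3. The groups $H^2(\mathcal G^+,V)$, $V\in\mathcal V$, are finite. Choose $m\geq2$ so large that all of them are inflated from $H^+=H\rtimes\langle\varphi\rangle$, where $H=\mathcal G/\mathcal G_m$. Choose subspaces
$$B_V\subseteq H^2(H^+,V)$$
which map isomorphically onto $H^2(\mathcal G^+,V)$. For $b\in B_V$ let $E^+_{V,b}$ be the corresponding extension of $H^+$ by $V$, and let $E_{V,b}$ be the preimage of $H$. Since $|D|$ is prime to $p$, we can fix a lift of $D$ to $E_{V,b}^+$. Then $E^+_{V,b}=E_{V,b}\rtimes\langle\varphi\rangle$.

The groups $H$ and $E_{V,b}$ are extensions of $G$ by $p$-groups. They have no quotient of order $p$, since $H^1(\mathcal G)=0$ and $V_G=0$. Hence their Schur multipliers are $p$-groups, and they are generated by the conjugates of $\tau$. By the theorem of Schur and Zassenhaus, the class of $\tau$ consists of all elements of order $e$ above its class in $G$. So by lemma 3.1 all these groups give admissible triples.

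An element $\alpha\in N_f(H)$ defines an $H^+$-extension $K|k_0$. Put $\Pi=G(L_K|k_0)$. We claim that for every large odd $n$ there are $f\in\mathcal M_n$ and $\alpha\in N_f(H)$ such that for all $V\in\mathcal V$
$$H^1(H^+,V)\to H^1(\Pi,V)\ \text{ is bijective},\qquad B_V\to H^2(\Pi,V)\ \text{ is injective}.\tag{4}$$

If the first condition fails, then $\Pi\to H^+$ lifts to a surjection onto $E^+_{V,0}$. If some $b\neq0$ vanishes in $H^2(\Pi,V)$, then it lifts to $E^+_{V,b}$. This lift is surjective, because $V$ is simple and the extension does not split.

In both cases the image of $\pi_f$ is a normal subgroup which maps onto $H$. It does not centralize $V$, so it contains $V$ and equals $E_{V,b}$. The inertia groups of $\Pi$ above $f$ have order $e$, and its decomposition group at $\infty$ is isomorphic to $D$. After conjugation by an element of $V$, the lift therefore belongs to $N_f(E_{V,b})$.

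Conjugation by $V^D$ produces $|V^D|$ different lifts of the same $\alpha$. If $b=0$, we can also apply the scalar automorphisms of $V$, and we obtain $(p-1)|V^D|$ lifts. By theorem 1.2 and proposition 3.3, the average number of $\alpha$ violating (4) is at most $\frac12+O(q^{-1/2})$. The average number of all $\alpha$ is $1+O(q^{-1/2})$. This proves the claim.

Fix an $\alpha$ satisfying (4). We show that $\Pi\cong\mathcal G^+$. Let $\hat\Pi$ be as in lemma 1.1. Its decomposition group at $\infty$ has the form $D\times W$ with a procyclic pro-$p$-group $W$, and $\Pi$ is the quotient of $\hat\Pi$ by the normal closure of $W$. A class in $H^1(\hat\Pi,\mathfrak g)$ restricts to a homomorphism $W\to\mathfrak g^D=0$, so it comes from $\Pi$. By (4) and proposition 3.2(ii),
$$H^1(\hat\Pi,\mathfrak g)=H^1(\Pi,\mathfrak g)=H^1(H^+,\mathfrak g)\subseteq H^1(\mathcal G^+,\mathfrak g)=0 .$$
Now lemma 1.1 gives $H^2(\hat\Pi,\mathfrak g)=0$. Hence $\hat\Pi\to H^+$ lifts successively to all groups $\mathcal G^+/\mathcal G_j$, $j>m$, and so to $\mathcal G^+$. The lift is surjective because $m\geq2$.

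The image of $W$ lies in $\mathcal G_1$ and commutes with a lift of $D$. Since $D$ has no invariants on any $\mathcal G_j/\mathcal G_{j+1}$, this image is trivial. We obtain an exact sequence
$$1\longrightarrow\mathcal N\longrightarrow\Pi\longrightarrow\mathcal G^+\longrightarrow1$$
with a pro-$p$-group $\mathcal N$. For every simple $\mathbb F_p[\mathcal G^+]$-module $V$ it gives the exact sequence
$$H^1(\mathcal G^+,V)\to H^1(\Pi,V)\to\mathrm{Hom}_\Pi(\mathcal N,V)\to H^2(\mathcal G^+,V)\to H^2(\Pi,V).$$

If $V\in\mathcal V$, the middle term vanishes by (4). If $\mathcal G$ acts trivially on $V$, then $H^2(\mathcal G^+,V)=0$ by proposition 3.2(ii). In this case also $H^1(\Pi,V)=0$, since $\mathbb F_{q^2}(t)$ has no unramified cyclic extension of degree $p$ in which $\infty$ splits. So $\mathrm{Hom}_\Pi(\mathcal N,V)=0$ for all simple $V$, and hence $\mathcal N=1$.

Let $k$ be the fixed field of $P\subseteq\mathcal G^+=\Pi$. The inertia groups of $\Pi$ and its decomposition groups above $\infty$ have order prime to $p$. Therefore $L_K|k$ is unramified and completely split at $S$. The field $L_K$ has no proper $p$-extension of this kind, so $L_k=L_K$ and $P_k\cong P$.

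Finally, $\pi_f$ maps onto $\mathcal G$, so the constant field of $k$ is $\mathbb F_{q^2}$. All zeros of $f$ ramify in $k$, so varying $n$ gives infinitely many fields. $\square$

**Remark:** Both theorems depend on the decomposition group at infinity having no fixed vector on the Lie algebra. At an archimedean prime this group has order at most 2, and an involution of a non-abelian Lie algebra always has a non-zero fixed vector. So the construction has no counterpart for number fields, in agreement with the conjecture.
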